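# Automatic continuity and strongly bounded generation in unitary groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tsankov proved that every homomorphism from the unitary group of Hilbert space to a separable topological group is continuous. We prove the same for the unitary and general linear groups of every properly infinite C\*-algebra, in the norm topology. This produces connected separable Banach–Lie groups with automatic continuity, such as $U(\mathcal O_2)$. We also prove it, in the strong topology, for the unitary group of every properly infinite von Neumann algebra with separable predual, and so for all such factors of types II$_\infty$ and III. Adapting Vlamis's combination of fragmentation and local strong distortion, we also show that the identity components of these groups are generated by strongly bounded sets.

## 1. Introduction

A topological group carries two structures, and one may ask how much of the topology is remembered by the multiplication. Vlamis [23] recently studied this question at large scale. He showed that for several transformation groups the coarse geometry depends only on the abstract group. We study it at small scale, for groups attached to operator algebras.

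**Definition 1.1.** A topological group has *automatic continuity* if every homomorphism from it to a separable topological group is continuous.

Examples include groups with ample generics [12] and homeomorphism groups of compact manifolds [15, 21]; see [22] for a survey. The groups $U(n)$ are not examples, because of the determinant. Tsankov [24] proved that $U(\ell^2)$, with the strong operator topology, is one. This raises the problem of deciding which unitary groups of operator algebras have automatic continuity.

The closest results we know beyond Tsankov's restrict the target. Dowerk–Thom [7] treated projective unitary groups of II$_1$ factors, and Chand–Robert [5] treated special unitary groups of many C\*-algebras. In both cases the target must admit a basis of conjugation-invariant identity neighborhoods. This excludes most Polish groups, including $U(\ell^2)$, infinite symmetric groups, and homeomorphism groups of manifolds. Our theorems allow every separable target.

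### Unitary groups of C\*-algebras

A unital C\*-algebra $A$ is *properly infinite* if it contains two isometries with orthogonal ranges. We give its unitary group $U(A)$ and its group of invertible elements $GL(A)$ the norm topology.

**Theorem 5.2.** *If $A$ is a properly infinite C\*-algebra, then $U(A)$ and $GL(A)$ have automatic continuity.*

**Example.** The theorem applies to the Cuntz algebras, to every unital purely infinite simple C\*-algebra, and to $B\otimes\mathcal O_\infty$ for every unital $B$. In particular, $U(\mathcal O_2)$ is a connected separable Banach–Lie group with automatic continuity. We know of no earlier non-discrete example that is both separable and Banach–Lie. Such a group has no small subgroups, whereas the proofs for the groups listed above make essential use of them.

In the other direction, a trace obstructs automatic continuity. For exact algebras it is the only obstruction after passing to matrices. Below, $\mathcal Z$ denotes the Jiang–Su algebra.

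**Corollary 5.4.** *Let $A$ be a separable, unital, exact C\*-algebra. Then $U(M_n(A))$ has automatic continuity for all large $n$ if and only if $A$ has no tracial state. If $A\cong A\otimes\mathcal Z$, then $U(A)$ has automatic continuity if and only if $A$ has no tracial state.*

### Unitary groups of von Neumann algebras

For a von Neumann algebra $M$ with separable predual, the natural topology on $U(M)$ is the strong topology, which is Polish. Continuity for this topology is a stronger conclusion than norm continuity.

**Theorem 6.3.** *If $M$ is a properly infinite von Neumann algebra with separable predual, then $U(M)$, with the strong topology, has automatic continuity.*

The case $M=B(\ell^2)$ is Tsankov's theorem, which our proof does not use. The theorem settles the problem outside type II$_1$.

**Corollary 6.4.** *Let $M$ be a von Neumann algebra with separable predual and no direct summand of type II$_1$. Then $U(M)$, with the strong topology, has automatic continuity if and only if $M$ is properly infinite.*

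We do not settle the type II$_1$ case. Our method needs infinitely many orthogonal projections equivalent to the unit.

Giordano–Pestov [8] showed that the unitary group of a continuous injective von Neumann algebra is extremely amenable. As the homeomorphism group of a compact metrizable space is separable, Theorem 6.3 removes the continuity hypothesis from their fixed point theorem.

**Corollary 1.2.** *Let $M$ be an injective factor of type II$_\infty$ or III with separable predual. Every action of the abstract group $U(M)$ by homeomorphisms of a non-empty compact metrizable space has a fixed point.* ∎

### Strongly bounded generation

Following [23], a subset of a group is *strongly bounded* if its diameter is finite in each left-invariant metric. A group generated by such a set is *SB-generated*, and it then has a quasi-isometry type that depends only on the abstract group.

**Theorem 4.3.** *Let $A$ be a properly infinite C\*-algebra, and let $G$ be $U(A)$ or $GL(A)$. The exponentials of the elements of norm at most one in the Lie algebra of $G$ form a strongly distorted generating set for the identity component $G_0$. In particular, $G_0$ is SB-generated.*

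Ando–Doucha–Matsuzawa [1] described the coarse geometry of $G_0$ as a topological group. Theorem 4.3 shows that this geometry is algebraic. Strong boundedness was proved for $U(\ell^2)$ by Ricard–Rosendal [19], and for unitary groups of properly infinite von Neumann algebras and II$_1$ factors by Dowerk [6]. Corollary 4.4 adds the purely infinite simple C\*-algebras.

### The method

The argument of [23] has two steps. First, an identity neighborhood is fragmented into a bounded product of subgroups with small support. Second, a sequence in one such subgroup is stored on disjoint copies of the support and recovered by commutators. We follow this plan for Theorem 4.3, with corners $pAp$ in place of balls.

For automatic continuity, a diagonal argument of Rosendal–Solecki [21], which resembles the second step, controls a homomorphism on some corner. We cannot choose that corner, and a norm-small conjugation moves it only slightly. The new ingredient is Theorem 3.2: if $p$ is equivalent to the unit, then four conjugates of its corner, by elements *arbitrarily close to the identity*, already generate a neighborhood of the identity in a bounded number of steps.

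## 2. Steinhaus groups and corners

In this section, we recall a criterion for automatic continuity and fix notation.

**Definition 2.1** ([21]). A subset $W$ of a group $G$ is *countably syndetic* if countably many left translates of $W$ cover $G$. A topological group is *$k$-Steinhaus* if $W^k$ contains an identity neighborhood for every symmetric countably syndetic $W$.

**Lemma 2.2** ([21]). *Let $\varphi\colon G\to H$ be a homomorphism to a separable topological group, let $V\subset H$ be an identity neighborhood, and let $k\in\mathbb N$. There is a symmetric countably syndetic $W\subset G$ with $\varphi(W^k)\subset V$. In particular, $k$-Steinhaus groups have automatic continuity.*

*Proof.* Choose a symmetric open identity neighborhood $V_0$ with $V_0^{2k}\subset V$, and set $W=\varphi^{-1}(V_0^2)$. Cover $H$ by countably many sets $h_jV_0$. If $\gamma_j\in\varphi^{-1}(h_jV_0)$, then $\varphi^{-1}(h_jV_0)\subset\gamma_jW$. Hence $W$ is countably syndetic. ∎

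From now on, $A$ is a properly infinite C\*-algebra, and $t_1,t_2\in A$ are isometries with $t_1^*t_2=0$. The isometries
$$s_j=t_2^{\,j}t_1\qquad(j\geq1)$$
have pairwise-orthogonal ranges, all dominated by $t_2t_2^*$.

The letter $G$ denotes either $U(A)$ or $GL(A)$. Its Lie algebra $\mathfrak g$ is, respectively, the space of skew-adjoint elements or all of $A$. Set
$$B(\delta)=\{g\in G:\|g-1\|<\delta\}.$$
The logarithm maps $B(1)$ into $\mathfrak g$, so $B(1)\subset G_0$. We write $[a,b]=aba^{-1}b^{-1}$ and $\operatorname{ad}(a)x=ax-xa$.

An element $g\in G$ is *supported on* a projection $p$ if $g-1\in pAp$. Elements supported on orthogonal projections commute. For an isometry $s$, the formula
$$\iota_s(g)=1+s(g-1)s^*$$
defines an isomorphism from $G$ onto the subgroup supported on $ss^*$. It satisfies $\|\iota_s(g)-1\|=\|g-1\|$ and $\iota_s\circ\iota_{s'}=\iota_{ss'}$.

Let $z_j$ be isometries with pairwise-orthogonal ranges, all dominated by a projection $P$. For $g_j\in G$, set
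$$\prod_j\iota_{z_j}(g_j):=1+\sum_j z_j(g_j-1)z_j^*. \tag{2.1}$$
If $g_j\in B(1/2)$ and $g_j\to1$, then the sum converges in norm and (2.1) lies in $G_0$. If $A$ is a von Neumann algebra and the $g_j$ are arbitrary unitaries, then the sum converges strongly and (2.1) is unitary. In both cases, for each $j$, the product equals $\iota_{z_j}(g_j)\,c$ with $c\in G$ supported on $P-z_jz_j^*$.

If $w$ is a partial isometry with $w^*w\perp ww^*$, then
$$S(w)=1+w+w^*-w^*w-ww^*$$
is a self-adjoint unitary supported on $w^*w+ww^*$. For $x\in w^*wAw^*w$, we have $S(w)xS(w)=wxw^*$. Every self-adjoint unitary is an exponential, and so lies in $G_0$.

Finally, we use two facts about real Banach spaces $X$ and $Y$. The surjective operators $X\to Y$ form a norm-open set, and the following holds.

**Theorem 2.3** (Graves [9]). *Let $F$ be a $C^1$ map from a neighborhood of $0\in X$ to $Y$, with $F(0)=0$ and $DF(0)$ surjective. Then the image under $F$ of every neighborhood of $0$ is a neighborhood of $0$.* ∎

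## 3. Fragmentation

In this section, we write elements near the identity in terms of a single corner, and then in terms of commutators. Both statements are proved in the Lie algebra and transferred to the group by Theorem 2.3. The inverse function theorem is also used in [5] to control commutators in unitary groups.

Fix an isometry $s\in A$, and set
$$p=ss^*,\qquad q=1-p,\qquad v=sq,\qquad e=vv^*.$$
Then $v^*v=q$, $e\leq p$, and $v^2=0$. For $\lambda\in\mathbb C$, define
$$R_\lambda=(p-e)+c_\lambda\,(e+q+\lambda v^*-\bar\lambda v),\qquad c_\lambda=(1+|\lambda|^2)^{-1/2}.$$
The element $\lambda v^*-\bar\lambda v$ is skew-adjoint with square $-|\lambda|^2(e+q)$, so $R_\lambda$ is unitary. It depends continuously on $\lambda$, and $R_0=1$.

**Lemma 3.1.** *Let $J$ be a closed two-sided ideal of $A$, let $r>0$, and let $(g_1,g_2,g_3,g_4)=(R_0,R_r,R_{-r},R_{ir})$. Then*
$$(x_1,\dots,x_4)\mapsto\sum_{k=1}^4 g_ksx_ks^*g_k^{-1} \tag{3.1}$$
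*maps $(\mathfrak g\cap J)^4$ onto $\mathfrak g\cap J$.*

*Proof.* Set $w_\lambda=p+\lambda v^*$ and $d_\lambda=(p-e)+c_\lambda e$. Then $w_\lambda p=w_\lambda$ and $R_\lambda p=w_\lambda d_\lambda$, and $d_\lambda$ is positive and invertible in $pAp$. As $sJs^*=pJp$, we get
$$R_\lambda sJs^*R_\lambda^*=w_\lambda Jw_\lambda^*.$$
For $x\in J$,
$$w_\lambda xw_\lambda^*=pxp+\lambda\,v^*xp+\bar\lambda\,pxv+|\lambda|^2\,v^*xv.$$
The functions $1,\lambda,\bar\lambda,|\lambda|^2$ are linearly independent on $\{0,r,-r,ir\}$. So the sum of the four subspaces $w_\lambda Jw_\lambda^*$ contains $pJp$, $v^*Jp$, $pJv$, and $v^*Jv$.

Every $y\in J$ decomposes as
$$y=pyp+v^*(vy)p+p(yv^*)v+v^*(vyv^*)v.$$
Hence (3.1) maps $J^4$ onto $J$. It commutes with the involution, so it also maps skew-adjoint quadruples onto the skew-adjoint part of $J$. ∎

Call a quadruple $(g_1,\dots,g_4)\in G^4$ *$s$-spanning* if (3.1) maps $\mathfrak g^4$ onto $\mathfrak g$.

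**Theorem 3.2** (Fragmentation Lemma). *Let $s\in A$ be an isometry.*

1. *The $s$-spanning quadruples form an open subset of $G^4$ whose closure contains $(1,1,1,1)$.*
2. *Let $(g_k)$ be $s$-spanning. For each $\delta>0$, there exists $\eta>0$ such that every $u\in B(\eta)$ can be written as*
$$u=\prod_{k=1}^4 g_k\,\iota_s(u_k)\,g_k^{-1},\qquad u_k\in B(\delta).$$
3. *Let $J$ be a closed two-sided ideal, and let $(g_k)$ be as in Lemma 3.1. Then $\eta$ can be chosen so that, whenever $u\in B(\eta)\cap(1+J)$, the $u_k$ can be taken in $1+J$.*

*Proof.* The operator (3.1) depends norm-continuously on $(g_k)$, so the set in (1) is open. Lemma 3.1, with $J=A$ and $r\to0$, gives the rest of (1).

For (2), define $F$ near $0\in\mathfrak g^4$ by
$$F(x_1,\dots,x_4)=\log\prod_{k=1}^4g_k\,\iota_s(e^{x_k})\,g_k^{-1}.$$
This map is smooth, $F(0)=0$, and $DF(0)$ is (3.1). Now apply Theorem 2.3.

For (3), note that $F$ sends small elements of $(\mathfrak g\cap J)^4$ into $\mathfrak g\cap J$, and that $\log u\in J$ for $u\in B(1)\cap(1+J)$. Apply Theorem 2.3 to this restriction of $F$, using Lemma 3.1. ∎

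The next lemma rests on the standard fact that elements of a properly infinite algebra are short sums of additive commutators (see [18]). We include the argument.

**Lemma 3.3.** *For each $\delta>0$, there exists $\eta>0$ such that every element of $B(\eta)$ is a product of four commutators $[a,b]$ with $a,b\in B(\delta)$.*

*Proof.* The operator $\Phi(y)=\frac12(t_1yt_1^*+t_2yt_2^*)$ on $A$ has norm $1/2$, so $\mathrm{id}-\Phi$ is onto. Moreover,
$$y-\Phi(y)=\tfrac12\operatorname{ad}(t_1^*)(t_1y)+\tfrac12\operatorname{ad}(t_2^*)(t_2y).$$
Write $t_1^*=a_1+ia_2$ and $t_2^*=a_3+ia_4$ with each $a_k$ skew-adjoint. It follows that
$$T(x_1,\dots,x_4)=\sum_k\operatorname{ad}(a_k)x_k$$
maps $A^4$ onto $A$. It commutes with the involution, so it maps $\mathfrak g^4$ onto $\mathfrak g$.

As $r\to0$, the operators
$$T_r(x_1,\dots,x_4)=r^{-1}\sum_k\big(e^{ra_k}x_ke^{-ra_k}-x_k\big)$$
converge to $T$ in norm. Fix $r>0$ such that $T_r$ is onto and each $e^{ra_k}$ lies in $B(\delta)$. The map
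$$(x_1,\dots,x_4)\mapsto\log\prod_k[e^{ra_k},e^{x_k}]$$
vanishes at $0$, where its derivative is $rT_r$. Apply Theorem 2.3. ∎

## 4. Local strong distortion

In this section, we prove Theorem 4.3.

**Definition 4.1** ([23], after [4]). A subset $E$ of a group is *strongly distorted* if there are $m\in\mathbb N$ and a sequence $(\ell_n)$ of integers with the following property. For each sequence $(g_n)$ in $E$, there is a set of at most $m$ group elements in which every $g_n$ is a word of length at most $\ell_n$.

Strongly distorted sets are strongly bounded, and a finite product of strongly distorted sets is strongly distorted [23, Lemmas 3.3 and 3.4].

The construction used in [23] repeats each term of a sequence infinitely often, and the resulting product would not converge in norm. We use instead the variant developed for diffeomorphisms by Avila [2] and Le Roux–Mann [14]. It stores small commutators and recovers larger elements as powers.

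**Lemma 4.2.** *There are an isometry $z\in A$ and unitaries $\sigma,\rho\in G_0$ with the following property. If $(a_n)_{n\geq0}$ and $(b_n)_{n\geq0}$ are sequences in $B(1/2)$ converging to $1$, then there are $\alpha,\beta\in G_0$ such that, for all $n$,*
$$\iota_z([a_n,b_n])=[\sigma^{-n}\alpha\sigma^n,\ \rho\sigma^{-n}\beta\sigma^n\rho].$$

*Proof.* Let $P=s_1s_1^*+s_2s_2^*$, and let $\theta\colon M_2(A)\to PAP$ be the $*$-isomorphism $(x_{jk})\mapsto\sum s_jx_{jk}s_k^*$. The matrix
$$m=\begin{pmatrix}s_1&1-s_1s_1^*\\0&s_1^*\end{pmatrix}=\begin{pmatrix}1-s_1s_1^*&s_1\\s_1^*&0\end{pmatrix}\begin{pmatrix}0&1\\1&0\end{pmatrix}$$
is a product of two self-adjoint unitaries. So $\sigma=\theta(m)+1-P$ is a unitary in $G_0$, supported on $P$, with $\sigma s_1=s_1^2$.

The isometries $z_n=s_1^{n+1}s_2$, for $n\geq0$, have pairwise-orthogonal ranges dominated by $P$, and $\sigma z_n=z_{n+1}$. Set
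$$z=z_0,\qquad f=P-zz^*,\qquad \rho=S(s_3f).$$
Then $\rho z=z$, and $\rho f\rho=s_3fs_3^*$ is orthogonal to $P$.

Let $\alpha=\prod\iota_{z_n}(a_n)$ and $\beta=\prod\iota_{z_n}(b_n)$, as in (2.1). Then
$$\sigma^{-n}\alpha\sigma^n=\iota_z(a_n)\,c\qquad\text{and}\qquad\rho\sigma^{-n}\beta\sigma^n\rho=\iota_z(b_n)\,c',$$
with $c$ supported on $f$ and $c'$ supported on $s_3fs_3^*$. These two projections and $zz^*$ are pairwise orthogonal, so $c$ and $c'$ cancel in the commutator. ∎

**Theorem 4.3.** *The set $E=\{e^x:x\in\mathfrak g,\ \|x\|\leq1\}$ generates $G_0$ and is strongly distorted in $G_0$. In particular, $G_0$ is SB-generated.*

*Proof.* As an identity neighborhood in a connected group, $E$ generates $G_0$. Let $z,\sigma,\rho$ be as in Lemma 4.2, and let $g_1,\dots,g_4\in G_0$ be a $z$-spanning quadruple from Lemma 3.1.

By Theorem 3.2 and Lemma 3.3, for each $n\geq1$ there exists $\eta_n>0$ such that every element of $B(\eta_n)$ is a product of sixteen factors
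$$g_k\,\iota_z([a,b])\,g_k^{-1},\qquad a,b\in B(2^{-n}).$$
Choose $N_n\in\mathbb N$ with $e^{1/N_n}-1<\eta_n$.

Let $(x_n)_{n\geq1}$ be a sequence in the unit ball of $\mathfrak g$. Factor each $e^{x_n/N_n}\in B(\eta_n)$ as above, and give its sixteen pairs $(a,b)$ the indices $16(n-1),\dots,16n-1$. Lemma 4.2 applies to the resulting sequences and yields $\alpha$ and $\beta$.

The commutator with index $j$ is a word of length $8j+8$ in $\alpha,\beta,\sigma,\rho$ and their inverses. Hence $e^{x_n}=(e^{x_n/N_n})^{N_n}$ is a word of length at most $16N_n(128n+2)$ in $\alpha,\beta,\sigma,\rho,g_1,\dots,g_4$ and their inverses. Neither this bound nor the number of letters depends on $(x_n)$. ∎

The identity component of $GL(A)$ is never strongly bounded, since the length function $\log\max(\|g\|,\|g^{-1}\|)$ is unbounded on it. Unitary groups can behave differently.

**Corollary 4.4.** *If $A$ is unital, purely infinite, and simple, then the identity component of $U(A)$ is strongly distorted, and hence strongly bounded.*

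*Proof.* Phillips [17] proved that the unitaries with finite spectrum are dense in the identity component. Each of them is $e^x$ with $\|x\|\leq\pi$, and so lies in $E^4$. As $B(1/2)\subset E$, the identity component equals $E^5$. ∎

## 5. Unitary groups of C\*-algebras

We now prove Theorem 5.2. We again store a sequence on orthogonal corners, but now use a countable covering to recover one of its terms. This is the diagonal argument of Rosendal–Solecki [21]; see also [15]. Part (2) of the lemma is for use in Section 6.

**Lemma 5.1.** *Let $W\subset G$ be symmetric and countably syndetic.*

1. *There are an isometry $s$ with $ss^*\leq t_2t_2^*$ and $\delta>0$ such that $\iota_s([a,b])\in W^8$ for all $a,b\in B(\delta)$.*
2. *If $A$ is a von Neumann algebra and $G=U(A)$, then $s$ can be chosen so that this holds for all $a,b\in G$.*

*Proof.* Write $G=\bigcup_{j\geq1}\gamma_jW$. Set $B_j=B(2^{-j})$ in case (1), and $B_j=G$ in case (2).

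*Claim.* Let $(z_j)_{j\geq1}$ be isometries with pairwise-orthogonal ranges dominated by a projection $P$. There is an index $j$ such that, for every $u\in B_j$, the set $W^2$ contains an element $\iota_{z_j}(u)\,c$ with $c$ supported on $P-z_jz_j^*$.

Let $Y_j$ be the set of $j$-th terms of sequences $(u_i)\in\prod_iB_i$ for which $\prod_i\iota_{z_i}(u_i)\in\gamma_jW$. Suppose that $Y_j\neq B_j$ for every $j$, and choose $u_j\in B_j\smallsetminus Y_j$. The product of this sequence lies in $G$ but in none of the sets $\gamma_jW$, which is absurd.

So $Y_j=B_j$ for some $j$. Given $u\in B_j$, both $u$ and $1$ lie in $Y_j$. Thus $\gamma_jW$ contains elements $\iota_{z_j}(u)c_1$ and $c_2$, with $c_1$ and $c_2$ supported on $P-z_jz_j^*$. Then
$$\iota_{z_j}(u)\,c_2^{-1}c_1=c_2^{-1}\iota_{z_j}(u)\,c_1\in W^2,$$
proving the claim.

Apply the claim to the isometries $s_1,s_2,\dots$ with $P=1$, obtaining an index $j$. Apply it again to $s_js_1,s_js_2,\dots$ with $P=s_js_j^*$, obtaining an index $i$. Set $s=s_js_i$, and let $a,b\in B_i\cap B_j$.

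As $\iota_{s_i}(a)\in B_j$, the first application gives $\iota_s(a)\,c\in W^2$ with $c$ supported on $1-s_js_j^*$. The second gives $\iota_s(b)\,c'\in W^2$ with $c'$ supported on $s_js_j^*-ss^*$. These two projections and $ss^*$ are pairwise orthogonal, so
$$\iota_s([a,b])=[\iota_s(a)c,\ \iota_s(b)c']\in W^8.\qquad∎$$

**Theorem 5.2.** *If $A$ is a properly infinite C\*-algebra, then $U(A)$ and $GL(A)$ are $144$-Steinhaus in the norm topology. In particular, they have automatic continuity.*

*Proof.* Let $W\subset G$ be symmetric and countably syndetic. By Lemmas 5.1 and 3.3, there are an isometry $s$ and $\delta>0$ with
$$\iota_s(B(\delta))\subset W^{32}.$$

The group $G$ is completely metrizable, so $W$ is somewhere dense by the Baire category theorem. Hence $W^2=W^{-1}W$ is dense in an open identity neighborhood $O$.

By Theorem 3.2(1), the $s$-spanning quadruples meet $O^4$ in a non-empty open set. So there is an $s$-spanning quadruple with $g_1,\dots,g_4\in W^2$. Theorem 3.2(2) now gives $\eta>0$ such that
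$$B(\eta)\subset\prod_{k=1}^4g_k\,\iota_s(B(\delta))\,g_k^{-1}\subset\big(W^2W^{32}W^2\big)^4=W^{144}.\qquad∎$$

We turn to the converse. In the rest of this section, the algebras are not assumed to be properly infinite.

**Proposition 5.3.** *If a separable unital C\*-algebra $A$ has a tracial state, then $U(A)$ does not have automatic continuity.*

*Proof.* Let $\tau$ be a tracial state, let $\Gamma=\tau_*(K_0(A))\subset\mathbb R$, and let $U_0$ be the identity component of $U(A)$. The de la Harpe–Skandalis determinant [11] is a homomorphism $\Delta\colon U_0\to\mathbb R/\Gamma$ with $\Delta(e^{2\pi ih})=\tau(h)+\Gamma$ for self-adjoint $h$. In particular, it is onto.

As $\Gamma$ is countable, there is a non-zero homomorphism $\chi\colon\mathbb R/\Gamma\to\mathbb Q$. The kernel of $\chi\circ\Delta$ is a proper subgroup of the connected group $U_0$, so it is not open. It has countable index in $U(A)$, because $U_0$ does. The action on its cosets is a discontinuous homomorphism to the symmetric group of a countable set. ∎

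**Corollary 5.4.** *Let $A$ be a separable, unital, exact C\*-algebra. Then $U(M_n(A))$ has automatic continuity for all large $n$ if and only if $A$ has no tracial state. If $A\cong A\otimes\mathcal Z$, then $U(A)$ has automatic continuity if and only if $A$ has no tracial state.*

*Proof.* A tracial state on $A$ induces one on each $M_n(A)$, so Proposition 5.3 gives one direction of both statements.

Suppose that $A$ has no tracial state. On a unital exact algebra, every 2-quasitrace is a trace [10]. A unital algebra with no normalized 2-quasitrace has $M_n(A)$ properly infinite for some $n$ [3]; see also [16]. In the Murray–von Neumann semigroup, this means that $k[1]\leq n[1]$ for all $k$. Hence $M_{n'}(A)$ is properly infinite for every $n'\geq n$, and Theorem 5.2 applies.

If $A\cong A\otimes\mathcal Z$, then this semigroup is almost unperforated [20]: the inequality $(n+1)x\leq ny$ implies $x\leq y$. Taking $x=2[1]$ and $y=[1]$ shows that $A$ itself is properly infinite. ∎

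## 6. Unitary groups of von Neumann algebras

Let $M$ be a properly infinite von Neumann algebra with separable predual, and fix a faithful normal state $\omega$. We keep the earlier notation, with $A=M$ and $G=U(M)$. The strong topology on $G$ is metrizable.

Theorem 5.2 controls the unitaries that are small in norm. The next lemma shows that it remains to control those with small support. Its proof is that of Saitô's noncommutative Egorov theorem [13].

**Lemma 6.1.** *Let $u_n\to1$ strongly in $G$. After passing to a subsequence, there are projections $q_1\geq q_2\geq\cdots$ with infimum $0$ and factorizations $u_n=u_n'u_n''$ in $G$ such that $\|u_n'-1\|\to0$ and $u_n''$ is supported on $q_n$.*

*Proof.* Set $y_n=u_n-1$. We first show that, for every projection $e$ and every $\varepsilon>0$, there is a projection $e'\leq e$ with $\omega(e-e')\leq\varepsilon$ such that $\|y_ne'\|\to0$ along a subsequence.

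Set $f_0=e$. Given $f_{j-1}$, use strong convergence to choose $n_j>n_{j-1}$ such that $h=f_{j-1}y_{n_j}^*y_{n_j}f_{j-1}$ satisfies $\omega(h)\leq\varepsilon2^{-j}j^{-2}$. Let $f_j$ be the spectral projection of $h$ for $[0,j^{-2}]$, taken in $f_{j-1}Mf_{j-1}$. Then $\|y_{n_j}f_j\|\leq1/j$. Also $f_{j-1}-f_j\leq j^2h$, so $\omega(f_{j-1}-f_j)\leq\varepsilon2^{-j}$. The projection $e'=\inf_jf_j$ is as required.

Now set $q_0=1$. At step $k$, apply the above to the current subsequence with $e=q_{k-1}$ and $\varepsilon=2^{-k}$, and set $q_k=e-e'$. Then $\omega(q_k)\leq2^{-k}$, and $\|y_n(1-q_k)\|\to0$ along the $k$-th subsequence. After a diagonal choice and reindexing, $\|y_n(1-q_n)\|\to0$.

As $u_n$ is unitary, $\|(1-q_n)y_n\|=\|y_n(1-q_n)\|$. Hence $a_n=1+q_ny_nq_n$ satisfies $\|a_n-u_n\|\to0$. Discarding finitely many terms, we may assume that each $a_n$ is invertible. The unitary $u_n''=a_n|a_n|^{-1}$ is supported on $q_n$, and $\|u_n''-u_n\|\to0$. Set $u_n'=u_n(u_n'')^{-1}$. ∎

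Every unitary in $M$ is $e^x$ for some $x\in\mathfrak g$ with $\|x\|\leq\pi$. Writing $e^x=(e^{x/N})^N$ and using Lemma 3.3, we obtain an integer $L$ such that every element of $G$ is a product of $L$ commutators.

The pigeonhole argument in the next lemma is modeled on the use of almost disjoint families in [21].

**Lemma 6.2.** *Let $W\subset G$ be symmetric and countably syndetic, and let $q_1\geq q_2\geq\cdots$ be projections with infimum $0$. There exists $m$ such that $\iota_{t_1}(u)\in W^{8L+4}$ for every unitary $u$ supported on $q_m$.*

*Proof.* By Lemma 5.1(2), there is an isometry $s$, with $ss^*$ orthogonal to $t_1t_1^*$, such that every unitary supported on $ss^*$ lies in $W^{8L}$. We will move $t_1q_mt_1^*$ under $ss^*$ by an element of $W^2$.

Index the isometries $ss_1,ss_2,\dots$ by the finite binary words $\nu$, and call them $v_\nu$. Set $r_n=q_n-q_{n+1}$. For an infinite binary sequence $x$, let $x|n$ be its initial word of length $n$, and define
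$$w_x=\sum_{n\geq1}v_{x|n}\,r_n\,t_1^*.$$
The summands are partial isometries with orthogonal initial projections and orthogonal final projections. So the sum converges strongly to a partial isometry, with
$$w_x^*w_x=t_1q_1t_1^*,\qquad w_xw_x^*=\sum_{n\geq1}v_{x|n}r_nv_{x|n}^*\leq ss^*.$$

There are uncountably many sequences, so for some $x\neq y$ the unitaries $S(w_x)$ and $S(w_y)$ lie in the same left translate of $W$. Then $g=S(w_y)S(w_x)\in W^2$.

Choose $m$ with $x|m\neq y|m$, and set $e=t_1q_mt_1^*$. The projection
$$f=S(w_x)\,e\,S(w_x)=\sum_{n\geq m}v_{x|n}r_nv_{x|n}^*$$
is dominated by $ss^*$, and so is orthogonal to $w_y^*w_y$. It is also orthogonal to $w_yw_y^*$, since no word $x|n$ with $n\geq m$ is an initial word of $y$. Therefore $S(w_y)f=f$, and $geg^{-1}=f\leq ss^*$.

If $u$ is supported on $q_m$, then $\iota_{t_1}(u)$ is supported on $e$. Its conjugate by $g$ is supported on $ss^*$, and so lies in $W^{8L}$. ∎

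**Theorem 6.3.** *If $M$ is a properly infinite von Neumann algebra with separable predual, then $U(M)$, with the strong topology, has automatic continuity.*

*Proof.* Let $\varphi\colon G\to H$ be a homomorphism to a separable topological group. By Theorem 5.2, $\varphi$ is norm continuous.

We first show that $\psi=\varphi\circ\iota_{t_1}$ is strongly continuous. As $G$ is metrizable, it is enough to show that every sequence $u_n\to1$ has a subsequence along which $\psi(u_n)\to1$. Pass to the subsequence given by Lemma 6.1. Norm continuity gives $\psi(u_n')\to1$.

Given an identity neighborhood $V\subset H$, use Lemma 2.2 to choose $W$ with $\varphi(W^{8L+4})\subset V$. Lemma 6.2 gives $m$ such that $\psi(u_n'')\in V$ for all $n\geq m$. Hence $\psi(u_n'')\to1$, and so $\psi(u_n)\to1$.

To pass from $\psi$ to $\varphi$, we fragment an entire sequence at once. Let $\mathcal A$ be the C\*-algebra of bounded sequences in $M$ that converge $*$-strongly, with the supremum norm. It contains $M$ as the constant sequences, so it is properly infinite. The sequences with limit $0$ form a closed two-sided ideal $\mathcal J$.

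Let $g_1,\dots,g_4\in U(M)$ be the unitaries of Lemma 3.1 for $s=t_1$ and $r=1$, viewed as constant sequences. Let $\eta$ be given by Theorem 3.2(3), applied to $U(\mathcal A)$ and $\mathcal J$ with $\delta=1$. Choose $N$ with $e^{\pi/N}-1<\eta$.

Now let $u_n\to1$ strongly in $G$, and let $x_n$ be the Borel logarithm of $u_n$ with argument in $(-\pi,\pi]$. It is skew-adjoint of norm at most $\pi$, and
$$x_n^*x_n\leq\tfrac{\pi^2}{4}(u_n-1)^*(u_n-1).$$
Thus $(x_n)\in\mathcal J$. The unitary $(e^{x_n/N})_n$ of $\mathcal A$ therefore lies in $1+\mathcal J$, within $\eta$ of the identity. By Theorem 3.2(3),
$$e^{x_n/N}=\prod_{k=1}^4g_k\,\iota_{t_1}(u_{k,n})\,g_k^{-1},$$
where $u_{k,n}\in G$ and $u_{k,n}\to1$ strongly as $n\to\infty$. Consequently,
$$\varphi(u_n)=\Big(\prod_{k=1}^4\varphi(g_k)\,\psi(u_{k,n})\,\varphi(g_k)^{-1}\Big)^N\longrightarrow1.\qquad∎$$

We finish with the classification stated in the introduction.

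**Corollary 6.4.** *Let $M$ be a von Neumann algebra with separable predual and no direct summand of type II$_1$. Then $U(M)$, with the strong topology, has automatic continuity if and only if $M$ is properly infinite.*

*Proof.* One direction is Theorem 6.3. If $M$ is not properly infinite, then it has a direct summand $M_n(Z)$ with $Z$ abelian and non-zero. The determinant gives a surjective homomorphism $U(M)\to U(Z)$.

The scalars in $U(Z)$ admit a non-zero homomorphism to $\mathbb Q$, and it extends to the abelian group $U(Z)$ because $\mathbb Q$ is divisible. We obtain a non-trivial homomorphism from the connected group $U(M)$ to the discrete group $\mathbb Q$. It cannot be continuous. ∎
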